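# Locally nilpotent ω-categorical groups are nilpotent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wilson's conjecture of 1981: every locally nilpotent ω-categorical group is nilpotent. It follows that every ω-categorical group is nilpotent-by-finite or interprets the atomless Boolean algebra. In particular, ω-categorical NIP groups are nilpotent-by-finite, as Krupiński conjectured. We also prove the analogue of Wilson's conjecture for Lie rings, in all characteristics.

## 1. Introduction

A countable structure $M$ is *ω-categorical* if $\operatorname{Aut}(M)$ has finitely many orbits on $M^n$ for every $n$.

Boissonneau, Papadopoulos and Touchard [BPT] showed that Mekler's construction transfers a large family of model-theoretic dividing lines from graphs to nilpotent groups. So nilpotent groups suffice to exhibit all these forms of tameness. For ω-categorical groups a converse has long been expected: tameness should force virtual nilpotence [Kr, DW]. The obstacle is the following conjecture, which [dET] calls the main open question on ω-categorical groups.

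**Conjecture** (Wilson [Wi]). Every locally nilpotent ω-categorical group is nilpotent.

### Previous results

- Wilson [Wi] proved the conjecture for soluble groups. Cherlin [Ch] proved its analogue for associative nilrings.
- An ω-categorical group is nilpotent-by-finite if it is stable [Fe, BCM], or more generally NSOP (Macpherson [Ma]). The same holds if it has NIP and finitely satisfiable generics (Krupiński [Kr]), or finite burden (Dobrowolski–Wagner [DW]). Krupiński conjectured that NIP alone suffices.
- D'Elbée [dE] proved Wilson's conjecture for 3-Engel groups and for 4-Engel groups of odd exponent.
- D'Elbée and Traustason [dET] proved the Lie analogue, suggested by Apps [Ap], for $n$-Engel Lie algebras of characteristic $p\ge n$. They deduced the conjecture for $p$-groups whose 3-generated subgroups have class less than $p$.

### New results

**Theorem A.** *Let $G$ be a locally nilpotent group such that $\operatorname{Aut}(G)$ has finitely many orbits on $G^6$. Then $G$ is nilpotent. In particular, Wilson's conjecture holds.*

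Since ω-categorical groups are locally finite, this covers all ω-categorical $p$-groups and all ω-categorical Engel groups.

For a finite non-abelian simple group $S$, let $B(S)$ be the group of continuous functions from the Cantor set to $S$. Let $B^-(S)$ be the subgroup of functions that are trivial at one chosen point.

**Corollary B.** *Let $G$ be a countable ω-categorical group.*

1. *$G$ has a finite characteristic series in which each factor is finite, elementary abelian, or of the form $B(S)$ or $B^-(S)$.*
2. *$G$ is nilpotent-by-finite or interprets the atomless Boolean algebra.*
3. *If $G$ is NIP, NTP$_2$, NIP$_k$ or NFOP$_k$, then $G$ is nilpotent-by-finite. The same holds if $G$ admits no $\mathcal K$-configuration (see [BPT]) for some class $\mathcal K$ of finite structures in a finite relational language.*

**Theorem C.** *Every ω-categorical Engel Lie ring is nilpotent.*

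The proof of Theorem A uses one deep result, a quantitative solution of the restricted Burnside problem. Put $T(d,1)=d$ and $T(d,h+1)=d^{T(d,h)}$.

**Fact 1.1** (Vaughan-Lee and Zelmanov [VZ1]; see also [VZ2]). *For each prime power $q$ there is $h=h(q)$ such that, for all $d\ge2$, every finite $d$-generated group of exponent dividing $q$ has order at most $T(d,h)$.*

What matters is that the height $h$ does not depend on $d$.

### Outline

The task is to rule out perfect characteristically simple $p$-groups. Section 2 will handle those with a non-trivial nilpotent normal subgroup, by constructing four cyclic modules that generate an arbitrarily large lattice. Section 3 shows that such a subgroup always exists: otherwise the $d$-generated subgroups would grow faster than Fact 1.1 allows. Section 4 deduces Theorem A and Corollary B. Section 5 proves Theorem C and is independent of Sections 3 and 4.

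### Conventions

Actions are on the right, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Commutators are left-normed, and $[N,{}_kE]=[N,E,\dots,E]$ with $k$ copies of $E$. The lower central series is written $\gamma_i$. "$d$-generated" means generated by at most $d$ elements. The augmentation ideal of $\mathbb F_pH$ is $I_H$.

Recall that $\gamma_m(E)-1$ lies in the $m$-th power of the augmentation ideal of $\mathbb ZE$. So if $E$ acts on an abelian group with a filtration $W_0\supseteq W_1\supseteq\cdots$, and $W_i(s-1)\subseteq W_{i+1}$ for all $i$ and all $s\in E$, then
$$W_i(w-1)\subseteq W_{i+m}\qquad\text{for all }w\in\gamma_m(E).\tag{1}$$

## 2. Nilpotent principal ideals

Let $H$ be a group and $V$ an $\mathbb F_p$-vector space. Let $h\mapsto e_h\in\operatorname{End}(V)$ be a map of one of two kinds:

- (a) $h\mapsto 1+e_h$ is a representation of $H$;
- (b) $e_{hh'}=e_h+e_{h'}$ for all $h,h'$.

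Let $R$ be the unital algebra generated by the $e_h$, and put $J_h=Re_hR$.

**Proposition 2.1.** *Suppose that a group $\Gamma$ acts by automorphisms on $H$ and $V$, with $(ve_h)^\gamma=v^\gamma e_{h^\gamma}$, and has finitely many orbits on $H$ and on $V^5$. If every $J_h$ is nilpotent, then all sufficiently long products $e_{h_1}\cdots e_{h_m}$ vanish.*

The idea of coding a long configuration in a few sums of products comes from Cherlin [Ch]. Identity (2) below resembles the Razmyslov–Zubrilin identities of PI theory. It plays the role that central polynomials play in [dET].

*Proof.* There are finitely many $\Gamma$-invariant submodules of $V$. The hypotheses pass to the factors of a maximal chain of them, and it suffices to show that every $e_h$ vanishes on every factor. So suppose, for a contradiction, that $V$ has no proper non-zero $\Gamma$-invariant submodule and that some $e_h\ne0$.

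The nilpotency index of $J_h$ is constant on $\Gamma$-orbits. So there is a largest $\nu\ge1$ such that $J_h^\nu\neq0$ for some $h$. Call a function
$$\Phi(x)=r_0e_xr_1e_x\cdots e_xr_\nu\qquad(r_i\in R)$$
from $H$ to $R$ a *form*. The values of forms span the non-zero $\Gamma$-invariant ideal $K=\sum_hJ_h^\nu$. Hence $VK=V$, and there are arbitrarily long non-zero products of values of forms.

*Step 1: an exchange identity.* For forms $\Phi,\Psi$, and for $r\in R$ and $x,y\in H$, we claim that
$$\Phi(x)\,r\,\Psi(x)=0,\qquad \Phi(x)\,r\,\Psi(y)=(-1)^\nu\,\Phi(y)\,r\,\Psi(x).\tag{2}$$
The first equation holds because $J_x^{\nu+1}=0$.

For the second, put $D(x,y)=\Phi(x)r\Psi(y)$. In both cases (a) and (b) we have $J_{x^{-1}}=J_x$ and
$$e_{xy}\equiv e_{yx}\equiv e_y \pmod{J_x},\qquad e_{x^{-1}}\equiv-e_x\pmod{J_x^2}.$$
Since $J_h^{\nu+1}=0$ for all $h$, the value of $D$ does not change when one argument is multiplied, on either side, by the other argument or its inverse. Inverting an argument multiplies $D$ by $(-1)^\nu$. Therefore
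$$D(x,y)=D(x,xy)=D(y^{-1},xy)=D(y^{-1},x)=(-1)^\nu D(y,x).$$

*Step 2: cyclic submodules code arbitrary subspaces.* Fix $n\geq 2$. Choose $v\in V$, a linear functional $\lambda$ on $V$, forms $\Phi_1,\dots,\Phi_{2n}$, and $b_1,\dots,b_n,s_1,\dots,s_n\in H$ such that
$$\lambda\big(v\,\Phi_1(b_1)\Phi_2(s_1)\,C_1B_1\big)=1,$$
where
$$C_1=\Phi_3(s_2)\cdots\Phi_{n+1}(s_n),\qquad B_1=\Phi_{n+2}(b_2)\cdots\Phi_{2n}(b_n).$$
For $k>1$, obtain $B_k$ from $B_1$ by replacing the argument $b_k$ by $b_1$ and multiplying by $(-1)^\nu$. Obtain $C_k$ from $C_1$ in the same way, replacing $s_k$ by $s_1$. By (2), for all $r\in R$,
$$\Phi_1(b_i)\,r\,B_k=\delta_{ik}\,\Phi_1(b_1)\,r\,B_1,\qquad \Phi_2(s_j)\,C_k=\delta_{jk}\,\Phi_2(s_1)\,C_1.\tag{3}$$
Define linear maps $\iota:\mathbb F_p^n\to V$ and $\pi:V\to\mathbb F_p^n$ by
$$\iota(\xi)=\sum_i\xi_i\,v\,\Phi_1(b_i)\Phi_2(s_1)C_1,\qquad \pi(u)=\big(\lambda(uB_k)\big)_{k\le n}.$$
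By (3), $\pi(\iota(\xi))=\xi$.

Let $Z\le\mathbb F_p^n$ be any subspace. Choose spanning vectors $\zeta_j=(\zeta_{j1},\dots,\zeta_{jn})$ for $j\le n$, and put
$$w=\sum_{i,j}\zeta_{ji}\,v\,\Phi_1(b_i)\Phi_2(s_j).$$
By (3), $wC_j=\iota(\zeta_j)$, and for every $r\in R$,
$$\pi(wr)=\sum_j\lambda\big(v\,\Phi_1(b_1)\Phi_2(s_j)\,r\,B_1\big)\,\zeta_j.$$
So the cyclic submodule $W=wR$ satisfies
$$\iota(Z)\subseteq W,\qquad \pi(W)\subseteq Z.\tag{4}$$
Condition (4) implies $\pi(W)=Z$. If it holds for $(Z,W)$ and $(Z',W')$, then it holds for $(Z+Z',W+W')$ and $(Z\cap Z',W\cap W')$.

*Step 3: four subspaces.* Take $n=2m$ and write $\mathbb F_p^n=Y\oplus Y$. Let $\tau$ be a nilpotent Jordan block of size $m$ on $Y$, and put
$$Z_1=Y\oplus0,\quad Z_2=0\oplus Y,\quad Z_3=\{(y,y):y\in Y\},\quad Z_4=\{(y,y\tau):y\in Y\}.$$
For $Y_0\le Y$, the operation
$$U\longmapsto\Big(\big(\big(((U+Z_2)\cap Z_4)+Z_1\big)\cap Z_3\big)+Z_2\Big)\cap Z_1$$
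sends $Y_0\oplus0$ to $Y_0\tau\oplus0$. So the $Z_i$ generate a lattice with more than $m$ elements. By Step 2, so do four cyclic submodules $w_1R,\dots,w_4R$.

Every member of the latter lattice is invariant under the stabiliser in $\Gamma$ of $(w_1,\dots,w_4)$. If $\Gamma$ has $N$ orbits on $V^5$, this stabiliser has at most $N$ orbits on $V$. Thus $m<2^N$ for every $m$, a contradiction. ∎

## 3. Finding a nilpotent normal subgroup

**Theorem 3.1.** *Let $G\neq1$ be a characteristically simple, locally finite $p$-group on which $\operatorname{Aut}(G)$ has finitely many orbits. Then $G$ has a non-trivial nilpotent normal subgroup.*

Fix such a $G$ for this section. It has finite exponent $q=p^e$. We may assume that $G$ is non-abelian, and hence perfect.

### 3.1. Growth and radicals

Let $c(d)$ be the largest nilpotency class of a $d$-generated subgroup of $G$. This function is non-decreasing and unbounded. By Fact 1.1, $c(d)\le T(d,h)$ for $d\ge2$.

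**Lemma 3.2.** *Let $\mu$ be a non-decreasing unbounded function with $1\le\mu\le c$. For all positive integers $A,C$ there is $d$ with*
$$\mu(d)>A\lceil\log_2\mu(Cd+2)\rceil.$$

*Proof.* Suppose not, and put $B=C+2$. Then $\mu(Bd)\ge2^{\mu(d)/A-1}$ for all $d\ge1$. Applying this twice gives $\mu(B^2d)\ge2^{\mu(d)}$ for all $d\ge d_0$, for some $d_0\geq 2$. So $\mu(B^{2k}d_0)$ is at least a tower of $k$ twos. But it is at most $T(B^{2k}d_0,h)$, which is bounded by a fixed iterate of the exponential function evaluated at $k$. This is impossible for large $k$. ∎

A *radical* $\rho$ assigns to each finite subgroup $F\le G$ a subgroup $\rho(F)\le F$, in such a way that

- $\rho(F_1)\le\rho(F_2)$ whenever $F_1\le F_2$;
- $\rho(F^\alpha)=\rho(F)^\alpha$ for all $\alpha\in\operatorname{Aut}(G)$.

In particular $\rho(F)\trianglelefteq F$. The radical is *non-trivial* if $\rho(F)\ne1$ for some $F$.

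**Lemma 3.3.** *For each non-trivial radical $\rho$ there is a constant $C$ such that, for all $d$, every $d$-generated subgroup of $G$ lies in $\rho(F)$ for some $Cd$-generated $F\le G$.*

*Proof.* The directed union $\bigcup_F\rho(F)$ is a non-trivial characteristic subgroup, so it equals $G$. Thus each $g\in G$ lies in some $\rho(F_g)$. As there are finitely many orbits, we can choose every $F_g$ to be $C$-generated, for a fixed $C$. Then $\langle g_1,\dots,g_d\rangle\le\rho(\langle F_{g_1},\dots,F_{g_d}\rangle)$. ∎

### 3.2. A faithful module with the shortest identity

For $H\le G$ and $n\ge1$, let $\mathfrak a_n(H)$ be the two-sided ideal of $\mathbb F_pH$ generated by

- the elements $(g-1)^n$ for $g\in H$;
- the sets $I_P^{\,c(d+1)}$, for all $d\geq 1$ and all $d$-generated $P\le H$.

An *$n$-module for $H$* is an $\mathbb F_pH$-module killed by $\mathfrak a_n(H)$. For finite $F$ put
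$$\kappa_n(F)=F\cap(1+\mathfrak a_n(F)).$$
Then $\kappa_n$ is a radical, and $\kappa_n(F)$ acts trivially on every $n$-module for $F$. Clearly $\kappa_1(F)=F$.

**Lemma 3.4.** *The radical $\kappa_q$ is trivial.*

*Proof.* Let $F\le G$ be finite, and let $A$ be a maximal abelian normal subgroup of $F$. Since $F$ is a $p$-group, $C_F(A)=A$.

Each factor $A^{p^i}/A^{p^{i+1}}$ is a $q$-module for $F$. Indeed, $(g-1)^q=g^q-1=0$, and $\langle v,P\rangle$ has class at most $c(d+1)$ whenever $v\in A$ and $P$ is $d$-generated.

Hence $[A,{}_e\,\kappa_q(F)]=1$. By (1), $\gamma_e(\kappa_q(F))\le C_F(A)=A$, so $\kappa_q(F)$ has derived length at most $e$. If $\kappa_q$ were non-trivial, Lemma 3.3 would make $G$ soluble. ∎

From now on, let $n$ be least such that $\kappa_n$ is trivial. Then $n\ge2$, and the radical $\kappa:=\kappa_{n-1}$ is non-trivial. Put
$$R=\mathbb F_pG/\mathfrak a_n(G).$$
Since $\mathfrak a_n(G)$ is the union of the $\mathfrak a_n(F)$, the group $G$ embeds in $R^\times$.

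For finite $F\le G$, let $a=a_F$ be the image of $1$ in the right module $R/I_FR$. This is an $n$-module for $G$, and $F$ fixes $a$. Our goal is to find $F$ and $1\ne w\in F$ such that $w$ fixes every point of the orbit $aG$.

### 3.3. Windows

A *window* for $F$ is a pair $(N,M)$ of finite subgroups of $G$, both normalised by $F$, with $M\trianglelefteq N$. Let
$$X(N,M)=\{ayM:y\in N\}$$
be the set of $M$-orbits in $aN$. The group $NF$ acts on this set. The action of $N$ is transitive and factors through $N/M$. An element $s\in F$ acts by $ayM\mapsto ay^sM$.

For a variety of groups $\mathfrak X$, let $\rho_{\mathfrak X}(F)$ be the group of elements of $F$ that act trivially on $X(N,M)$ for every window with $N/M\in\mathfrak X$.

This defines a radical. Invariance under automorphisms is clear. If $F_1\le F_2$, then every window for $F_2$ is a window for $F_1$, and there is a $G$-module map sending $a_{F_1}$ to $a_{F_2}$. This gives monotonicity.

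Call a window *small* if $N\le\langle F,z\rangle$ for some $z\in G$. **In the definition of $\rho_{\mathfrak X}(F)$ it suffices to consider small windows.** Indeed, given a window $(N,M)$ and $z\in N$, put $N_0=\langle z^F\rangle$ and $M_0=M\cap N_0$. Then $(N_0,M_0)$ is small and $N_0/M_0$ embeds in $N/M$. An element of $F$ that fixes $azM_0$ also fixes $azM$.

We first show that $\rho_{\mathfrak X}$ is non-trivial for the variety $\mathfrak A$ of abelian groups. We then pass in finitely many steps to a variety containing $G$.

### 3.4. Abelian windows

In the next two lemmas, $F\le G$ is finite, $E=\kappa(F)$, and $N\le G$ is a finite subgroup normalised by $F$.

**Lemma 3.5.** *$E$ acts trivially on $aI_N/aI_N^2$.*

*Proof.* This quotient is an $NF$-module on which $N$ acts trivially. It is spanned by the images of the vectors $a(y-1)$, for $y\in N$. For $s\in F$ we have $a(sy-1)=a(y-1)$, and so
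$$0=a(sy-1)^n=a(y-1)(sy-1)^{n-1}\equiv a(y-1)(s-1)^{n-1}\pmod{aI_N^2}.$$
The relations $I_P^{\,c(d+1)}=0$ are inherited from $R/I_FR$. So the quotient is an $(n-1)$-module for $F$. ∎

**Lemma 3.6.** *Suppose $aI_N^{2L}=0$, where $L\ge1$. Then $N_1=[N,E,E,E]$ satisfies $aI_{N_1}^{L}=0$.*

*Proof.* Give an element $y-1$ with $y\in\gamma_i(N)$ the weight $2i-1$. More precisely, let $\Lambda_k\subseteq\mathbb F_pN$ be the span of all products
$$(y_1-1)\cdots(y_m-1),\qquad m\ge0,\quad y_j\in\gamma_{i_j}(N),\quad \sum_j(2i_j-1)\ge k.$$
The spaces $\Lambda_k$ are invariant under conjugation by $F$. We have $\Lambda_0=\mathbb F_pN$, $\Lambda_k\Lambda_l\subseteq\Lambda_{k+l}$ and $\Lambda_{2k}\subseteq I_N^k$.

For $y\in\gamma_i(N)$ and $y'\in\gamma_{j}(N)$,
$$yy'-y'y=y'y\,([y,y']-1)\in\Lambda_{(2i-1)+(2j-1)+1}.$$
So the graded ring $\bigoplus_k\Lambda_k/\Lambda_{k+1}$ is commutative.

Put $W_k=a\Lambda_k$, so that $W_{4L}=0$. Clearly $W_k(y-1)\subseteq W_{k+1}$ for $y\in N$. We claim that also $W_k(s-1)\subseteq W_{k+1}$ for $s\in E$.

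Let $x=x_1\cdots x_m$ be a product as above, with $x_j=y_j-1$ and total weight $k$. Since $s$ fixes $a$, we have $ax(s-1)=a(x^s-x)$. Moreover
$$x^s-x=\sum_j x_1\cdots x_{j-1}\,(x_j^s-x_j)\,x_{j+1}^s\cdots x_m^s.$$
Fix $j$ and write $i=i_j$. By commutativity, the $j$-th summand is congruent modulo $\Lambda_{k+1}$ to $(x_j^s-x_j)u$, for some $u\in\Lambda_{k-(2i-1)}$. Lemma 3.5, applied to $\gamma_i(N)$, gives
$$a(x_j^s-x_j)=ax_j(s-1)\in aI_{\gamma_i(N)}^2\subseteq W_{4i-2}\subseteq W_{2i}.$$
So $a(x_j^s-x_j)u\in W_{k+1}$. This proves the claim.

Thus $NE$ acts trivially on each $W_k/W_{k+1}$. Since $N_1\le\gamma_4(NE)$, (1) gives $W_kI_{N_1}\subseteq W_{k+4}$. Hence $aI_{N_1}^L\subseteq W_{4L}=0$. ∎

**Proposition 3.7.** *The radical $\rho_{\mathfrak A}$ is non-trivial.*

*Proof.* Let $F$ be $d$-generated. Put $E=\kappa(F)$ and $t=\lceil\log_2c(d+2)\rceil$, and note that $t\geq 1$.

Let $(N,M)$ be a small window with $N/M$ abelian. As $N$ lies in a $(d+1)$-generated subgroup, the definition of $R$ gives $aI_N^{2^t}=0$. All the groups $[N,{}_jE]$ are normalised by $F$, so we may apply Lemma 3.6 $t$ times. We find that $[N,{}_{3t}E]$ lies in the stabiliser $N_a$ of $a$.

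As an $F$-set, $X(N,M)$ is the abelian group $U=N/N_aM$, with $F$ acting by conjugation. We have just shown that $[U,{}_{3t}E]=1$. By (1), $\gamma_{3t}(E)$ acts trivially on $U$. So for every $d$-generated $F$,
$$\gamma_{3\lceil\log_2c(d+2)\rceil}\big(\kappa(F)\big)\le\rho_{\mathfrak A}(F).\tag{5}$$

Let $C$ be the constant of Lemma 3.3 for $\kappa$. By Lemma 3.2, choose $d$ with $c(d)>3\lceil\log_2c(Cd+2)\rceil$. Take a $d$-generated subgroup $P$ of class $c(d)$, and a $Cd$-generated subgroup $F$ with $P\le\kappa(F)$. By (5), $1\ne\gamma_{c(d)}(P)\le\rho_{\mathfrak A}(F)$. ∎

### 3.5. Gluing windows

Choose $r\ge0$ with $2^r+2>c(3)+r$. For $0\le k\le r$, let $\mathfrak X_k$ be the variety of groups in which every $(2^k+2)$-generated subgroup is nilpotent of class at most $c(3)+k$. Put $\mathfrak X_{r+1}=\mathfrak A$.

Then $G\in\mathfrak X_0$. By the choice of $r$, all groups in $\mathfrak X_r$ are nilpotent of class at most $c(3)+r$.

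Let $\theta_k(P)$ be the least normal subgroup of $P$ with quotient in $\mathfrak X_k$, and let $\theta_k^j$ be the $j$-th iterate of $\theta_k$. These are verbal subgroups, so they are monotone in $P$ and commute with homomorphic images. Also $\theta_k(P)\le [P,P]$. Put
$$b=\max\{q,\ c(3)+r\}.$$

**Lemma 3.8.** *Let $k<r$, $P\in\mathfrak X_k$, $H\le P$ and $z\in P$. If $[H,H^z]=1$, then $H\in\mathfrak X_{k+1}$.*

*Proof.* We use the familiar device for saving generators in a wreath product. Put $m=2^k+1$, so that $2m=2^{k+1}+2$, and let $x_1,\dots,x_{2m}\in H$. For $i\le m$ put $u_i=x_i\,x_{m+i}^z$.

Both $H^z$ and $H^{z^{-1}}$ centralise $H$. So $u_i$ and $u_i^{z^{-1}}$ normalise $H$, and they induce the same automorphisms of $H$ as $x_i$ and $x_{m+i}$ respectively. They all lie in $\langle z,u_1,\dots,u_m\rangle$, which is $(2^k+2)$-generated. Hence the image of $\langle x_1,\dots,x_{2m}\rangle$ in $H/Z(H)$ has class at most $c(3)+k$. The group itself therefore has class at most $c(3)+k+1$. ∎

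**Lemma 3.9.** *Let $k\le r$, and let $N\in\mathfrak X_k$ have exponent dividing $q$. Suppose that $Q\trianglelefteq K\trianglelefteq N$ and $\bigcap_{z\in N}Q^z=1$. Then $\theta_{k+1}^b(Q)=1$.*

*Proof.* If $k=r$, then $N$ has derived length at most $b$ and we are done. Let $k<r$ and fix $z\in N$. For non-empty $I\subseteq\mathbb Z/q$ and $1\le t\le q$, put
$$Q_I=\bigcap_{i\in I}Q^{z^i},\qquad D_t=\prod_{|I|=t}Q_I.$$
Each $Q_I$ is normal in $K$. So $D_1\ge\dots\ge D_q$ are normal subgroups of $K\langle z\rangle$, with $Q\le D_1$ and $D_q\le Q^z$.

Let $t<q$. For distinct sets $I,J$ of size $t$,
$$[Q_I,Q_J]\le Q_{I\cup J}\le D_{t+1}.$$
Since $I$ is a non-empty proper subset of $\mathbb Z/q$, we have $I+1\ne I$. Also $Q_I^z=Q_{I+1}$. By Lemma 3.8, the image of $Q_I$ in $K\langle z\rangle/D_{t+1}$ lies in $\mathfrak X_{k+1}$. These images commute pairwise and generate $D_t/D_{t+1}$. So $D_t/D_{t+1}$ is a quotient of their direct product, and it lies in $\mathfrak X_{k+1}$.

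Hence $\theta_{k+1}^{q-1}(Q)\le D_q\le Q^z$. This holds for every $z\in N$, and the lemma follows. ∎

**Lemma 3.10.** *Let $k\le r$. Let $(N,M)$ and $(N,M_1)$ be windows for $F$, with $M\le M_1$ and $N/M\in\mathfrak X_k$. If $E\le F$ acts trivially on $X(N,M_1)$ and on $X(M_1,M)$, then $\theta_{k+1}^{b+1}(E)$ acts trivially on $X(N,M)$.*

*Proof.* Put $X=X(N,M)$. The $M_1$-orbits on $X$ form a system of blocks for $NF$. The set of blocks is naturally $X(N,M_1)$, and the block containing $aM$ is $B=X(M_1,M)$. So $E$ preserves every block and fixes $B$ pointwise.

Replace $N$ and $E$ by their images in $\operatorname{Sym}(X)$. Then $N\in\mathfrak X_k$. Let $K$ be the kernel of the action of $N$ on the set of blocks, and let $Q$ be the kernel of the action of $K$ on $B$. Since $N$ is transitive, $\bigcap_{z\in N}Q^z=1$. By Lemma 3.9, $\theta_{k+1}^b(Q)=1$.

Let $z\in N$ and $s,s'\in E$. The element $y=[z,s]=(s^{-1})^zs$ lies in $N$ and preserves every block, so $y\in K$. Since $s^z$ fixes $Bz$ pointwise, $y$ agrees with $s$ on $Bz$. The element $[y,s']$ lies in $K$ and fixes $B$ pointwise, so it lies in $Q$. It agrees with $[s,s']$ on $Bz$.

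Thus the group induced by $[E,E]$ on $Bz$ is contained in the group induced by $Q$. So $\theta_{k+1}^b([E,E])$ acts trivially on every block. Finally, $\theta_{k+1}(E)\le [E,E]$. ∎

Write $\rho_k=\rho_{\mathfrak X_k}$.

**Proposition 3.11.** *Let $0\le k\le r$. If $\rho_{k+1}$ is non-trivial, then so is $\rho_k$.*

*Proof.* If $G\in\mathfrak X_{k+1}$, then every window has quotient in $\mathfrak X_{k+1}$, so $\rho_{k+1}(F)\le\rho_k(F)$ for all $F$. We may therefore assume $G\notin\mathfrak X_{k+1}$. Write $\theta=\theta_{k+1}$. Then $\theta(G)=G$, by characteristic simplicity.

Let $\ell(d)$ be the least $j$ such that $\theta^j(P)=1$ for every $d$-generated $P\le G$. Then $\ell$ is non-decreasing and $1\le\ell\le c$. It is unbounded, because $G=\theta^j(G)$ is the union of the groups $\theta^j(P)$ over finite $P\le G$.

Let $F$ be $d$-generated. Put $E=\rho_{k+1}(F)$ and $t=\lceil\log_2\ell(d+2)\rceil$. Given a small window $(N,M)$ with $N/M\in\mathfrak X_k$, put $N_i=\theta^i(N)M$. These groups are normal in $N$ and normalised by $F$. They satisfy
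$$N_0=N,\qquad N_{2^t}=M,\qquad N_i/N_{i+1}\in\mathfrak X_{k+1}.$$
So $E$ acts trivially on each $X(N_i,N_{i+1})$. By Lemma 3.10 and induction on $j$, the group $\theta^{(b+1)j}(E)$ acts trivially on each $X(N_i,N_{i+2^j})$. Taking $i=0$ and $j=t$, we obtain, for every $d$-generated $F$,
$$\theta^{(b+1)\lceil\log_2\ell(d+2)\rceil}\big(\rho_{k+1}(F)\big)\le\rho_k(F).\tag{6}$$

Let $C$ be the constant of Lemma 3.3 for $\rho_{k+1}$. By Lemma 3.2, choose $d$ with $\ell(d)>(b+1)\lceil\log_2\ell(Cd+2)\rceil$. Take a $d$-generated $P$ with $\theta^{\ell(d)-1}(P)\ne1$, and a $Cd$-generated $F$ with $P\le\rho_{k+1}(F)$. By (6), $1\ne\theta^{\ell(d)-1}(P)\le\rho_k(F)$. ∎

### 3.6. Proof of Theorem 3.1

By Propositions 3.7 and 3.11, the radical $\rho_0$ is non-trivial. Choose a finite $F$ and $1\ne w\in\rho_0(F)$.

For every $g\in G$, the pair $(\langle g^F\rangle,1)$ is a window with quotient in $\mathfrak X_0$. So $w$ fixes $ag$. The vectors $ag$ span $R/I_FR$, and therefore the two-sided ideal $J=R(w-1)R$ is contained in $I_FR$.

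By induction, $J^m\subseteq I_F^mR$ for all $m\geq 1$, since
$$J^{m+1}\subseteq I_F^mRJ=I_F^mJ\subseteq I_F^{m+1}R.$$
The ideal $I_F$ is nilpotent because $F$ is a finite $p$-group. So $J$ is nilpotent, and $1+J$ is a nilpotent normal subgroup of $R^\times$. As $G$ embeds in $R^\times$, the group $G\cap(1+J)$ is a nilpotent normal subgroup of $G$ containing $w$. ∎

## 4. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** If $g\in G$ had infinite order, the pairs $(g,g^i)$ would lie in distinct orbits. So $G$ is periodic, and hence locally finite and of finite exponent. It is the direct product of finitely many characteristic Sylow subgroups, so we may assume that $G$ is a $p$-group.

There are finitely many characteristic subgroups of $G$. Fix a maximal chain of them. Each factor has no proper non-trivial $\operatorname{Aut}(G)$-invariant subgroup. So each factor is characteristically simple, and it has finitely many automorphism orbits on 6-tuples.

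*Every factor $H$ is abelian.* By Theorem 3.1 and characteristic simplicity, $H$ is generated by its nilpotent normal subgroups. By Fitting's theorem, $\langle h^H\rangle$ is nilpotent for every $h\in H$.

Choose $y$ of order $p$ in the centre of a non-trivial nilpotent normal subgroup. Then $V=\langle y^H\rangle$ is elementary abelian, and $H$ acts on it by conjugation. In the notation of Section 2,
$$VJ_h^m=[V,{}_m\langle h^H\rangle]\le\gamma_m(\langle h^H\rangle),$$
so each $J_h$ is nilpotent. The stabiliser $\Gamma$ of $y$ in $\operatorname{Aut}(H)$ preserves $V$ and has finitely many orbits on $H^5$. By Proposition 2.1, $H$ acts nilpotently on $V$. So $Z(H)\ne1$, and hence $H=Z(H)$.

Thus $G$ is soluble and all the factors are elementary abelian. Wilson [Wi] settled the soluble ω-categorical case, and we include the short argument under our hypothesis.

*$G$ centralises every factor $V$.* Otherwise, let $A$ be the last non-trivial term of the derived series of $G/C_G(V)$. The operators $h-1$ on $V$, for $h\in A$, are nilpotent and commute. So Proposition 2.1 applies to $A$ and $V$, with $\Gamma=\operatorname{Aut}(G)$, and gives $C_V(A)\ne1$. This subgroup is $\operatorname{Aut}(G)$-invariant, so it equals $V$. But $A\neq 1$ acts faithfully on $V$, a contradiction.

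The chain is therefore a central series, and $G$ is nilpotent. ∎

For Corollary B we use two further published results.

**Fact 4.1** (Wilson [Wi], Apps [Ap]). *A countably infinite, characteristically simple, ω-categorical group is elementary abelian, or of the form $B(S)$ or $B^-(S)$, or a perfect $p$-group.*

**Fact 4.2** (Archer–Macpherson [AM]). *A countable soluble ω-categorical group that is not nilpotent-by-finite interprets the countable atomless Boolean algebra.*

**Proof of Corollary B.** (1) Apply Fact 4.1 to the infinite factors of a maximal characteristic series. Theorem A excludes the last case.

(2) Suppose that some factor is $B(S)$ or $B^-(S)$. In this factor, the normal closure of $f$ consists of the functions supported inside the support of $f$. So inclusion of supports is invariant under automorphisms, and hence definable. The supports contained in a fixed non-empty support form an atomless Boolean algebra, which is therefore interpretable in $G$.

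Otherwise all infinite factors are abelian. The intersection of the centralisers of the finite factors is then a soluble characteristic subgroup of finite index, and Fact 4.2 applies to it.

(3) All the listed properties pass to interpretable structures. By (2), it suffices to show that the atomless Boolean algebra has none of them.

The formula $0\ne x\le y$ has TP$_2$, as witnessed by independent finite partitions of $1$.

Now let $E$ be any $k$-ary relation on a finite set $A$. Choose disjoint non-zero elements $\beta_t$ for $t\in E$, and put $x_i(a)=\bigvee\{\beta_t:t_i=a\}$ for $a\in A$ and $i\le k$. Then
$$E(a_1,\dots,a_k)\iff x_1(a_1)\wedge\dots\wedge x_k(a_k)\ne0.$$
So one formula codes all finite $k$-ary relations. Using one tuple of coordinates for each relation symbol gives a $\mathcal K$-configuration for every $\mathcal K$ as in the statement. By compactness we also obtain IP$_k$ and FOP$_k$ for every $k\geq 1$. ∎

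## 5. Lie rings

We work in a countable ω-categorical structure and allow parameters in interpretations. We use the following standard facts. Naming finitely many elements preserves ω-categoricity. Invariant sets are definable. Interpretable algebraic structures are locally finite.

**Proposition 5.1.** *Let $L$ be an interpretable Lie $\mathbb F_p$-algebra and $V$ an interpretable $L$-module on which each element of $L$ acts nilpotently. Suppose that, for some $m\ge1$ and scalars $\lambda_\sigma$ with $\lambda_{\mathrm{id}}=1$,*
$$\sum_{\sigma\in S_m}\lambda_\sigma\,v\,x_{\sigma(1)}\cdots x_{\sigma(m)}=0\qquad(v\in V,\ x_i\in L).\tag{7}$$
*Then $L$ acts nilpotently on $V$.*

*Proof.* We use induction on $m$. The case $m=1$ is trivial, so let $m>1$.

Name the parameters of the interpretation. Pass to a factor of a maximal chain of $\emptyset$-definable submodules, and divide $L$ by the kernel of its action. We may thus assume that $V$ is faithful and has no proper non-zero $\emptyset$-definable submodule. We must show that $L=0$. Note that a $\emptyset$-definable ideal $I$ that acts nilpotently is zero, because $VI$ is then a proper $\emptyset$-definable submodule.

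*Step 1: annihilators.* Let $a$ be a vector in an interpretable quotient module of $V$, and put $S=\{x\in L:ax=0\}$. For $z\in L$ and $x\in S$ we have $(az)x=a[z,x]$. So $aL$ is an $S$-module isomorphic to $L/S$.

In (7), take $v=a$, $x_1=z$ and $x_2,\dots,x_m\in S$. Only the terms with $\sigma(1)=1$ survive. Hence the $S$-module $aL$ satisfies an identity of the form (7) of degree $m-1$. By induction, $[L,{}_kS]\subseteq S$ for some $k$. Therefore
$$[L,\gamma_{k+j}(S)]\subseteq[L,{}_{k+j}S]\subseteq\gamma_{j+1}(S)\qquad(j\ge1).$$
In particular, if $\gamma_t(S)=\gamma_{t+1}(S)$, then $\gamma_t(S)$ is an ideal of $L$.

*Step 2: principal ideals.* The number of subsets of $L$ definable over a pair $(w,v)\in L\times V$ is bounded independently of the pair. Choose $t$ larger than this bound.

Let $R$ be the unital algebra of operators on $V$ generated by $L$. Let $w\in\gamma_t(L)$ and $J=RwR$. We claim that $J$ is nilpotent.

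The submodules $V_i=\{v:vJ^i=0\}$ are definable over $w$, so $V_i=V_{i+1}$ for some $i$. Suppose that $V_i\ne V$. Choose a finite subalgebra $F$ with $w\in\gamma_t(F)$. By local finiteness and Engel's theorem, $F$ kills some non-zero $a=v+V_i\in V/V_i$.

Let $S\supseteq F$ be the annihilator of $a$. All terms of its lower central series are definable over $(w,v)$, so $\gamma_t(S)=\gamma_{t+1}(S)$. By Step 1, $\gamma_t(S)$ is an ideal of $L$. It contains $w$ and kills $a$. The vectors killed by an ideal form a submodule, so $aJ=0$. Thus $v\in V_{i+1}=V_i$, a contradiction. This proves the claim.

*Step 3.* Apply Proposition 2.1, case (b), to the additive group of $\gamma_t(L)$. By Step 2, this ideal acts nilpotently, so it is zero and $L$ is nilpotent. The centre of $L$ acts by commuting nilpotent operators, so Proposition 2.1 shows that it too acts nilpotently. Hence the centre is zero, and $L=0$. ∎

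**Proof of Theorem C.** Let $L$ be an ω-categorical Engel Lie ring. Since there are finitely many orbits on pairs, there is $m$ with $(\operatorname{ad}x)^m=0$ for all $x$. By inclusion–exclusion,
$$\sum_{\sigma\in S_m}\operatorname{ad}x_{\sigma(1)}\cdots\operatorname{ad}x_{\sigma(m)}=\sum_{I\subseteq\{1,\dots,m\}}(-1)^{m-|I|}\Big(\operatorname{ad}\sum_{i\in I}x_i\Big)^m=0.$$
The additive group of $L$ has finite exponent. So $L$ has a finite series of ideals with factors of the form $kL/pkL$, with $p$ prime. Each such factor is an interpretable module for $L/pL$. By Proposition 5.1, $L$ acts nilpotently on every factor. Hence $L$ is nilpotent. ∎

## References

[Ap] A. B. Apps, On the structure of ℵ₀-categorical groups, *J. Algebra* 81 (1983), 320–339.

[AM] R. Archer and D. Macpherson, Soluble omega-categorical groups, *Math. Proc. Cambridge Philos. Soc.* 121 (1997), 219–227.

[BCM] W. Baur, G. Cherlin and A. Macintyre, Totally categorical groups and rings, *J. Algebra* 57 (1979), 407–440.

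[BPT] B. Boissonneau, A. Papadopoulos and P. Touchard, Mekler's construction and Murphy's law for 2-nilpotent groups, arXiv preprint, March 2024.

[Ch] G. Cherlin, On ℵ₀-categorical nilrings, *Algebra Universalis* 10 (1980), 27–30; part II, *J. Symbolic Logic* 45 (1980), 291–301.

[dE] C. d'Elbée, Lie methods for countably categorical Engel groups: the Wilson conjecture for 4-Engel 5-groups, arXiv:2608.15664.

[dET] C. d'Elbée and G. Traustason, Wilson conjecture for omega-categorical Lie algebras, the Kostrikin case, arXiv:2612.00351.

[DW] J. Dobrowolski and F. O. Wagner, On ω-categorical groups and rings of finite burden, *Israel J. Math.* 236 (2020), 801–839.

[Fe] U. Felgner, ℵ₀-categorical stable groups, *Math. Z.* 160 (1978), 27–49.

[Kr] K. Krupiński, On ω-categorical groups and rings with NIP, *Proc. Amer. Math. Soc.* 140 (2012), 2501–2512.

[Ma] H. D. Macpherson, Absolutely ubiquitous structures and ℵ₀-categorical groups, *Quart. J. Math. Oxford* 39 (1988), 483–500.

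[VZ1] M. Vaughan-Lee and E. I. Zelmanov, Upper bounds in the restricted Burnside problem II, *Internat. J. Algebra Comput.* 6 (1996), 735–744.

[VZ2] M. Vaughan-Lee and E. I. Zelmanov, Bounds in the restricted Burnside problem, *J. Austral. Math. Soc. Ser. A* 67 (1999), 261–271.

[Wi] J. S. Wilson, The algebraic structure of ℵ₀-categorical groups, in *Groups – St Andrews 1981*, London Math. Soc. Lecture Note Ser. 71, Cambridge University Press, 1982, 345–358.
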